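\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Linear Speedup Is Optimal in Fixed Dimension:\\
Lower Bounds for Decentralized Stochastic Nonconvex Optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Stochastic Push-Pull and related methods are judged by whether, and how soon, they reach the
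rate $\sigma\sqrt{L\Delta/(nT)}$ of centralized SGD. The lower bounds behind this benchmark
need a dimension that grows polynomially with $T$, so they eventually say nothing about
problems of a given size. We prove that the benchmark is optimal, up to an absolute constant,
in every dimension $p\ge14$: any randomized algorithm needs $\Omega(L\Delta\sigma^2\eps^{-4})$
stochastic gradients to find an $\eps$-stationary point. This holds for identical local
functions and additive Gaussian noise, and it appears to be new even for a single agent. The
$\eps^{-3}$ barrier for variance reduction also holds for $p\ge14$. For $p\ge41$ we give a
lower bound on every directed graph, which determines the optimal transient time on rings,
grids and exponential graphs. Some condition on $p$ is necessary: on every strongly connected
graph we obtain the rate $\widetilde O(1/T)$ for $p\le3$ and $\widetilde O(T^{-2/3})$ for $p=4$.
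\end{abstract}

\section{Introduction}

Let $n$ agents, joined by a directed communication graph, seek a stationary point of
\begin{equation}\label{eq:obj}
f(x)=\frac1n\sum_{i=1}^n f_i(x),\qquad x\in\R^p .
\end{equation}
Each $f_i$ is $L$-smooth and may be nonconvex, and $f(0)-\inf f\le\Delta$. In each round,
agent $i$ draws one stochastic gradient of $f_i$, with variance at most $\sigma^2$, and sends
messages to its out-neighbors.

After $T$ rounds, centralized minibatch SGD returns a point $\hat x$ with
\begin{equation}\label{eq:bench}
\E\norm{\nabla f(\hat x)}^2\lesssim\sigma\sqrt{\frac{L\Delta}{nT}}
\end{equation}
once $T$ is large \cite{GL}. A decentralized method that does the same has \emph{linear
speedup}, and the number of rounds that pass before \eqref{eq:bench} holds is its
\emph{transient time}. You and Pu \cite{YP} give a condition on the weight matrices under which
Stochastic Push-Pull has linear speedup. They also show that their upper bound never yields a
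larger speedup.

These guarantees describe a fixed problem as $T$ grows. The lower bounds that are used to call
them optimal do not. To rule out accuracy $\eps$, those bounds spend a new coordinate on each of
about $L\Delta/\eps^2$ steps, so the dimension must grow at least like $\sqrt{nT}$. Two
questions therefore remain. In a given dimension, is \eqref{eq:bench} the best possible rate?
And is the transient phase unavoidable? We show that both answers are yes once $p$ exceeds an
absolute constant, and that the first answer is no when $p\le4$.

\subsection{Related Works}

Linear speedup for nonconvex problems was shown for decentralized SGD in \cite{Lian}. For
Push-Pull it was proved on spanning trees in \cite{YPtree}, under a condition on the weights in
\cite{YP}, and on all strongly connected digraphs in \cite{LLY}.

The bounds $\Omega(\eps^{-4})$ and, under mean-squared smoothness, $\Omega(\eps^{-3})$ are due
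to Arjevani et al.\ \cite{ACD}, who build on the chain function of \cite{CDHS}. The
decentralized lower bounds of \cite{LD,Yuan,LHXY,TR,Ty} use chains of the same kind. All of
them require a dimension polynomial in $1/\eps$. The bounds in \cite{DS} concern SGD itself
rather than arbitrary algorithms.

In fixed dimension, the existing theory treats exact oracles. It begins with Vavasis \cite{Va}
and includes gradient flow trapping \cite{BM,HZ} and the one-dimensional case \cite{CBS}. The
closest result is the recent preprint \cite{FD}, which shows that gradient descent is optimal in
a fixed dimension when the oracle is exact. We do not use it, and it does not give a stochastic
bound by the usual route. That route \cite{ACD} reveals a hidden gradient of norm $G$ with
probability about $G^2/\sigma^2$, and it needs $G\lesssim\eps$. The walls of a narrow valley of
depth $\Delta$ have $G$ near $\sqrt{L\Delta}$, and noise hardly hides them.

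Several ingredients below are borrowed. Hiding a solution at the end of a valley goes back to
\cite{HPV,Va}, random valleys appear in \cite{BM}, and recursively nested random paths are used
with exact oracles in \cite{FD2}. Bounding the information in Gaussian answers by the chain rule
is standard \cite{RR}. Our method for $p\le4$ adds a multiscale estimator to the trapping scheme
with two parallel cuts of Hollender and Zampetakis \cite{HZ}.

\subsection{Main Contribution}

\begin{itemize}
\item For every $p\ge14$, any algorithm needs $nT\gtrsim L\Delta\sigma^2/\eps^4$
(Theorem~\ref{thm:main}). Thus SGD is minimax optimal in fixed dimension, and so is the leading
term of every method with linear speedup. To our knowledge, no $\eps^{-4}$ lower bound for
general algorithms was known in a dimension independent of $\eps$.
\item Under mean-squared smoothness the bound is $nT\gtrsim L\Delta\sigma/\eps^3$, again for
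$p\ge14$ (Corollary~\ref{co:mss}).
\item For $p\ge41$ we quantify the additional cost of an arbitrary directed graph
(Theorem~\ref{thm:graph}). On the usual topologies, the optimal transient time is
$\Theta(nD^2)$, where $D$ is the diameter (Corollary~\ref{co:transient}).
\item For $p\le4$ the benchmark \eqref{eq:bench} can be beaten by a power of $T$, and the
diameter enters the round complexity only additively (Theorem~\ref{thm:low}).
\end{itemize}
We do not settle the dimensions $5\le p\le13$.

\subsection{Notation}

Norms are Euclidean, $a_+=\max\{a,0\}$, and $B(R)$ is the ball of radius $R$ about the origin of
$\R^k$. The symbols $\lesssim$ and $\gtrsim$ hide absolute constants, and $\widetilde O$ hides
logarithmic factors. For a target accuracy $\eps$ we write
\[
\cK=\frac{L\Delta}{\eps^2},\qquad h=\frac{\sigma^2}{n\eps^2}.
\]
Linear speedup then means $T=O(\cK h)$. In Section~\ref{sec:prelim} and its proofs, $C$ denotes
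constants that depend only on $k$.

\subsection{Organization}

Section~\ref{sec:setup} fixes the model. Section~\ref{sec:prelim} builds and analyzes the hard
instance, and Section~\ref{sec:results} states the complexity results.
Section~\ref{sec:concl} lists open questions. The longer proofs are in the appendix.

\section{Setup}\label{sec:setup}

\subsection{Assumptions}

\begin{assumption}[Communication Graph]\label{a:graph}
The graph is strongly connected. We write $\dist(i',i)$ for the length of a shortest directed
path from $i'$ to $i$, and $D=\max\{1,\max_{i',i}\dist(i',i)\}$.
\end{assumption}

Under the common-root condition of \cite{YP}, the union of the pull graph and the push graph
satisfies Assumption~\ref{a:graph}. The case $n=1$ is allowed.

\begin{assumption}[Objectives]\label{a:smooth}
Every $f_i$ is bounded below and has an $L$-Lipschitz gradient, and $f(0)-\inf f\le\Delta$.
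\end{assumption}

\begin{assumption}[Oracles]\label{a:var}
A query by agent $i$ at $x$ returns $g_i(x,\xi)$ for a fresh independent sample $\xi$, where
$\E g_i(x,\xi)=\nabla f_i(x)$ and $\E\norm{g_i(x,\xi)-\nabla f_i(x)}^2\le\sigma^2$.
\end{assumption}

We call an instance \emph{Gaussian} if $f_1=\dots=f_n$ and $g_i(x,\xi)=\nabla f(x)+\xi$, where
$\xi$ is a centered Gaussian vector with a fixed covariance of trace $\sigma^2$.

\subsection{Algorithms}

\begin{definition}\label{def:alg}
An algorithm has a random seed shared by all agents. The query of agent $i$ in round $t$ is a
measurable function of the seed and of the answers \emph{visible} to it. These are the answers
received by agents $i'$ in rounds $t'\le t-\max\{1,\dist(i',i)\}$. The output $\hat x$ after $T$
rounds is a measurable function of the seed and all answers.
\end{definition}

Memory, local computation and message length are unrestricted, and there is no linear-span
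condition. In particular, the definition covers Stochastic Push-Pull with any weights and any
rule for averaging the iterates. The algorithms in our upper bounds deliver $\hat x$ to every
agent.

Let $\cR_p(T)$ be the infimum over algorithms of the supremum of $\E\norm{\nabla f(\hat x)}^2$
over all instances on $\R^p$ that satisfy Assumptions~\ref{a:smooth} and~\ref{a:var}. Given
$\Gamma\ge1$, the \emph{optimal transient time} $T_{\rm tr}$ is the least $T_0$ such that
$\cR_p(T)\le\Gamma\sigma\sqrt{L\Delta/(nT)}$ for all $T\ge T_0$.

For comparison, run $\lceil4\cK\rceil$ steps of SGD with stepsize $1/L$. In each step, sample for
$\lceil2h\rceil$ rounds and flood the results for $D$ rounds. By the standard analysis
\cite{GL}, a random iterate has $\E\norm{\nabla f(\hat x)}^2\le\eps^2$. Together with
$\norm{\nabla f(0)}^2\le2L\Delta$, this gives the known bound
\begin{equation}\label{eq:upper}
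\cR_p(T)\lesssim\sigma\sqrt{\frac{L\Delta}{nT}}+\frac{L\Delta D}{T}.
\end{equation}

\section{Preliminary Results}\label{sec:prelim}

\subsection{Influence of the Graph}

The graph enters through the number of samples that one agent can collect in time $s$:
\[
V(s)=\max_i\sum_{i'}\bigl(s-\dist(i',i)\bigr)_+ .
\]
The inverse of $V$ is a version of the equilibrium time of \cite{TR}. A query in round $t$ sees
at most $V(t)$ answers, and none if $t=1$. Visibility is transitive by the triangle inequality.
Since $V$ is convex and $V(0)=0$,
\begin{equation}\label{eq:V}
V(s/r)\le V(s)/r\qquad(r\ge1).
\end{equation}
For $0<\alpha<1$, let $D_\alpha$ be the least integer $r$ such that some agent is reached within
$r$ steps from more than $\alpha n$ agents. Then $V(D_\alpha)\le\alpha nD_\alpha$.

\subsection{The Hard Instance and Supporting Lemmas}

Fix $k\ge13$ and write $x=(u,y)\in\R\times\R^k$. The objective is essentially $u-\Phi(u,y)$, where
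$\Phi\ge0$ is the depth of an excavation. Where the depth does not grow with $u$, the objective
increases in $u$. At one small moving spot the depth grows at rate about $2$, so the objective
decreases in $u$. Sloping walls separate the two regions, and so there is no stationary point
before the excavation ends.

The excavation is a chain of wide flat \emph{rooms} joined by narrow \emph{passages}. A room is
hard to find because it is small compared with the region in which it lies. Its \emph{door} is
hard to find because it is small compared with the room. The only cheap way to the door leads
through a smaller copy of the whole construction, dug into the floor of the room.

\paragraph{Scales.} Put $b=17/21$. Let $K_0<\dots<K_J$, with $J\ge1$, be powers of two such that
\begin{equation}\label{eq:scales}
K_j^b\le K_{j-1}\le2K_j^b,
\end{equation}
and set $K_{J+1}=K_J^{1/b}$. Throughout, $K_0$ exceeds a large constant that depends only on $k$.
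Define
\[
m_j=K_j/K_{j-1},\qquad w_j=2^jK_j^{1/2},\qquad A_j=2^{-j-1}K_j^b,\qquad R_j=A_j/40 .
\]
At level $j$ there are $m_j$ rooms, placed at random in $B(R_j)$. A passage has length $A_j$ and
radius $w_j$. Since $K_j\ge K_{j-1}^{6/5}$, a factor $C^j$ is smaller than any fixed positive
power of $K_j$. As $b^2>1/2$, it follows that
\begin{equation}\label{eq:order}
2\cdot4^j\le w_{j-1}\le w_j\le R_{j-1}\le R_j/3\qquad(j\ge1).
\end{equation}
The total length of level $j$ is $\ell_j$, where $\ell_0=K_0$ and
$\ell_j=m_j\ell_{j-1}+(m_j+1)A_j$. We have $\ell_j/K_j\le\ell_{j-1}/K_{j-1}+2^{-j}$, so
$\ell_j\le2K_j$.

\paragraph{Profiles.} For $\rho\ge0$ let
\[
\beta_j(y;\rho)=\Bigl(1-\frac{(\norm y-\rho)_+^2}{w_j^2}\Bigr)_+^2,\qquad
\beta_j(y)=\beta_j(y;0),\qquad U_j=\sum_{q=0}^jK_q\beta_q .
\]
Note that $\beta_0\le\beta_1\le\cdots$. Let $\eta(v)=3v^2-2v^3$ on $[0,1]$, extended by $0$ on the
left and by $1$ on the right.

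\paragraph{Landscapes.} A level-$j$ landscape is a random function $\Phi_j$ on
$[0,\ell_j]\times\R^k$ together with an \emph{exit} $z$ that is uniform in $B(R_j)$. At level $0$,
\[
\Phi_0(u,y)=(K_0+2u)\,\beta_0\bigl(y-\eta(u/K_0)z\bigr).
\]
Let $j\ge1$, $m=m_j$ and $A=A_j$. Draw $c_1,\dots,c_{m+1}$ uniformly from $B(R_j)$, and draw
level-$(j-1)$ landscapes $\Phi^{(1)},\dots,\Phi^{(m)}$ with exits $z^{(1)},\dots,z^{(m)}$. All draws
are independent. The exit is $z=c_{m+1}$, and the doors are $d_l=c_l+z^{(l)}$. Set $c_0=d_0=0$,
$\rho_0=\rho_{m+1}=0$, and $\rho_l=2R_{j-1}$ for $1\le l\le m$.

Divide $[0,\ell_j]$ into passage $0$, room $1$, passage $1$, \dots, room $m$, passage $m$. The rooms
are closed intervals of length $\ell_{j-1}$, and the passages have length $A$. Let $u_l$ be the
left end of room $l$, with $u_0=0$ and $u_{m+1}=\ell_j$. Put $H_l=K_j+2u_l$ and
$\delta_l=u_{l+1}-u_l$. In room $l$,
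\begin{equation}\label{eq:room}
\Phi_j(u,y)=H_l\,\beta_j(y-c_l;\rho_l)+\Phi^{(l)}(u-u_l,\,y-c_l).
\end{equation}

In passage $l$, let $v\in[0,A]$ be the distance of $u$ from its left end. For $r=1,\dots,4$, the
function $\eta_r=\eta(4v/A-r+1)$ rises from $0$ to $1$ in the $r$th quarter. Define
$\theta(v)=2v^2-v^3$ on $[0,1]$, $\theta(v)=v$ on $[1,A-1]$, and $\theta(v)=A-\theta(A-v)$ on
$[A-1,A]$. Then $|v-\theta|\le1$ and $0\le\theta'\le4/3$, and $\theta'$ vanishes at both ends.
With $c(v)=d_l+\eta_3\,(c_{l+1}-d_l)$ and $\tilde y=y-c(v)$, set
\begin{equation}\label{eq:pass}
\begin{aligned}
\Phi_j(u,y)={}&(1-\eta_1)H_l\,\beta_j(y-c_l;\rho_l)
 +(\eta_1H_l+2\eta_2\delta_l)\,\beta_j(\tilde y;\eta_4\rho_{l+1})\\
&+U_{j-1}(\tilde y)+2\bigl((1-\eta_2)\delta_l-A+\theta\bigr)\beta_{j-1}(\tilde y)
 +2(v-\theta)\beta_0(\tilde y).
\end{aligned}
\end{equation}
The first quarter fills in the old room except at its door. The second transfers the depth
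gained in that room to level $j$. The third moves to $c_{l+1}$, and the fourth opens the next room.

\begin{lemma}\label{l:geom}
The following statements hold for every realization, with $C$ independent of $j$.
\begin{enumerate}
\item[(a)] $\Phi_j$ vanishes for $\norm y\ge2R_j$, and $0\le\Phi_j\le CK_j$. Its gradient is
$C$-Lipschitz and has norm at most $C\sqrt{K_j}$.
\item[(b)] If $\norm{\nabla_y\Phi_j}\le1/8$ at a point, then $\partial_u\Phi_j\le1/2$ or
$\partial_u\Phi_j\ge3/2$ there.
\item[(c)] Let $j\ge1$. For $u\le A_j/4$, $\Phi_j$ is a nonincreasing function of $\norm y$, and in
(b) the first alternative holds if $\norm y\ge1$ and the second if $\norm y<1$. For
$u\ge\ell_j-A_j/4$, $\Phi_j$ vanishes when $\norm{y-z}\ge w_j$. In both ranges,
$0\le\partial_u\Phi_j\le3$.
\end{enumerate}
\end{lemma}
\begin{proof}See Appendix~\ref{pf:geom}.\end{proof}

We next close the two ends. Let $\varphi(u)$ equal $e^{u-1}$ for $u\le1$, equal $u$ on
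$[1,\ell_J-1]$, and equal $\ell_J-e^{\ell_J-1-u}$ for $u\ge\ell_J-1$. Let $\psi(0)=0$ and
$\psi'(r)=\min\{1,r_+\}$. The normalized objective is
\begin{equation}\label{eq:f0}
f_0(u,y)=u+\psi\Bigl(\sqrt{1+\norm y^2}-2(u-1)\Bigr)-\Phi_J(\varphi(u),y).
\end{equation}

\begin{lemma}\label{l:f0}
The gradient of $f_0$ is $C$-Lipschitz, and $f_0(0)-\inf f_0\le CK_J$. If
$\norm{\nabla f_0(u,y)}<1/8$, then $\norm{y-z}\le w_J$, where $z$ is the exit of $\Phi_J$.
\end{lemma}
\begin{proof}See Appendix~\ref{pf:f0}.\end{proof}

The \emph{field} $F$ of a level-$j$ landscape is $\nabla\Phi_j$, extended by zero outside
$[0,\ell_j]\times\R^k$. For $j\ge1$ and $1\le l\le m_j$, let $\cG_l$ be the $\sigma$-algebra
generated by $c_1,\dots,c_l$ and $\Phi^{(1)},\dots,\Phi^{(l)}$, including their exits. We use two
truncations of $F$.
\begin{itemize}
\item $F_l$ equals $F$ up to the end of room $l$, equals the gradient of the first term of
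\eqref{eq:pass} in passage $l$, and is zero afterwards. It is $\cG_l$-measurable.
\item $F_l^+$ equals $F$ for $u<u_{l+1}$ and is zero afterwards. It is determined by $\cG_l$ and
$c_{l+1}$.
\end{itemize}
Put $\kappa_j(y)=\min\{1,w_{j+1}/\norm y\}^k$ and $\zeta_j=K_j^{-kb(1-b)}$. The next lemma says
that truncation is hard to notice away from the current door.

\begin{lemma}\label{l:hide}
Fix $x=(u,y)$. For $0\le j\le J$, the level-$j$ exit satisfies
$\E\kappa_j(y-z)\le C\zeta_{j+1}$. For $j\ge1$,
\[
\E\bigl[\norm{F(x)-F_l(x)}^2\bigm|\cG_l\bigr]\le CK_j\bigl(\kappa_{j-1}(y-d_l)+\zeta_j\bigr),
\qquad
\E\bigl[\norm{F(x)-F_l^+(x)}^2\bigm|\cG_l\bigr]\le CK_j\zeta_j .
\]
\end{lemma}
\begin{proof}See Appendix~\ref{pf:hide}.\end{proof}

\subsection{Information Analysis}

Gaussian answers leak information gradually, so there is no single moment at which a door is
discovered. We measure progress by a game instead.

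Fix a noise level $S>0$ and an integer $\tau\ge1$. Set $\nu=1/882$ and
\[
\gamma=kb(1-b)-2-2\nu=\frac{68k-883}{441},\qquad N_j=\frac{\tau K_j}{K_0},\qquad
M_j=K_{j+1}^{2+\gamma+\nu}.
\]
Thus $\zeta_j=K_j^{-2-\gamma-2\nu}$. The condition $k\ge13$ is what makes $\gamma$ positive.

The \emph{level-$j$ game} lasts $N_j$ rounds. The agents choose queries as in
Definition~\ref{def:alg}. A query at $x$ returns $F(x)+\xi$, where $F$ is the field of a random
level-$j$ landscape and $\xi\sim\mathcal N(0,\frac S{k+1}I)$ is fresh. In round $t$, agent $i$ also
makes a guess $a_i^{(t)}\in\R^k$, which receives no answer. If $j\ge1$, a guess may use the seed and
all earlier answers. If $j=0$, it may use only the seed and the visible answers.

A strategy fixes in advance weights $\omega_i^{(t)}\ge0$ whose sum is at most $M_j$. It
\emph{wins} in the first round $t$ for which
\[
\sum_{t'\le t}\sum_i\omega_i^{(t')}\kappa_j\bigl(a_i^{(t')}-z\bigr)\ge1 .
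\]
Its payoff is then $1-t/N_j$, and the payoff is zero if it never wins. Let $\Psi_j$ be the
supremum of the expected payoff over all strategies.

\begin{lemma}\label{l:game}
Suppose that
\begin{equation}\label{eq:cond}
n\tau\le SK_0^\gamma,\qquad\text{and either }\tau=1\text{ or }V(\tau)\le S/K_0^2 .
\end{equation}
Then $\Psi_0\le CK_1^{-\nu}$, and $\Psi_j\le\Psi_{j-1}+CK_j^{-\nu/2}$ for $1\le j\le J$. In
particular, $\Psi_J\le1/4$.
\end{lemma}
\begin{proof}See Appendix~\ref{pf:game}.\end{proof}

The loss per level is additive and summable. This is why the final bound contains no
logarithmic factor, although the number of levels is unbounded.

\begin{lemma}\label{l:core}
Assume \eqref{eq:cond}. Let every agent hold the random function $f_0$, observed with additive
noise $\mathcal N(0,\frac S{k+1}I)$. Then every algorithm with $T\le N_J/4$ satisfies
$\Prob(\norm{\nabla f_0(\hat x)}<1/8)\le1/2$.
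\end{lemma}
\begin{proof}
A player of the level-$J$ game can simulate this oracle at $(u,y)$. It queries $(\varphi(u),y)$
and multiplies the first coordinate of the answer by $\varphi'(u)\in(0,1]$. It restores the
variance of that coordinate with independent Gaussian noise. It then subtracts the result from
the gradient of the first two terms of \eqref{eq:f0}, which are known.

Run the algorithm in this way, and guess the $y$-part of $\hat x$ in round $T+1$ with weight one.
By Lemma~\ref{l:f0}, this guess wins whenever $\norm{\nabla f_0(\hat x)}<1/8$. Since $N_J\ge4$, we
have $T+1\le N_J/2$, so the payoff is then at least $1/2$. Now apply $\Psi_J\le1/4$.
\end{proof}

\section{Complexity Results}\label{sec:results}

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property. Let $p\ge14$, $\eps\le\sigma$ and
$\eps^2\le cL\Delta$. For every graph on $n\ge1$ agents and every algorithm with
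\[
T\le c\,\frac{L\Delta\sigma^2}{n\eps^4},
\]
there is a Gaussian instance on $\R^p$, satisfying Assumptions~\ref{a:smooth} and~\ref{a:var}, on
which $\Prob(\norm{\nabla f(\hat x)}\ge2\eps)\ge1/2$. Consequently,
\[
\cR_p(T)\gtrsim\min\Bigl\{L\Delta,\ \sigma^2,\ \sigma\sqrt{\frac{L\Delta}{nT}}\Bigr\}.
\]
\end{theorem}
\begin{proof}See Appendix~\ref{pf:main}.\end{proof}

\begin{remark}
Fix the graph and $p\ge14$. By Theorem~\ref{thm:main} and \eqref{eq:upper}, $\cR_p(T)$ equals
$\sigma\sqrt{L\Delta/(nT)}$ up to absolute constants for all large $T$. Hence no algorithm has a
superlinear speedup, and the leading term $\sigma/\sqrt{nT}$ obtained for Push-Pull in
\cite{YP,LLY} is optimal in each of these dimensions.
\end{remark}

Variance reduction requires the stronger assumption
\begin{equation}\label{eq:mss}
\E\norm{g_i(x,\xi)-g_i(x',\xi)}^2\le L^2\norm{x-x'}^2,
\end{equation}
under which $O(\eps^{-3})$ evaluations suffice \cite{FLLZ}. This exponent is also optimal in
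fixed dimension.

\begin{corollary}\label{co:mss}
There is an absolute constant $c>0$ with the following property. Let $p\ge14$ and
$\eps\le c\min\{\sigma,L\Delta/\sigma\}$. Suppose an algorithm makes at most
$cL\Delta\sigma/\eps^3$ gradient evaluations in total, and may reuse any sample at adaptively
chosen points. Then some instance with identical local functions satisfies
Assumptions~\ref{a:smooth} and~\ref{a:var} and \eqref{eq:mss}, and has
$\Prob(\norm{\nabla f(\hat x)}\ge2\eps)\ge1/2$.
\end{corollary}
\begin{proof}See Appendix~\ref{pf:mss}.\end{proof}

\subsection{Necessary Condition for Linear Speedup}

The network as a whole draws $\sigma^2/\eps^2$ samples in $h$ rounds. Linear speedup fails if
every agent needs much longer than this to collect that many.

\begin{theorem}\label{thm:graph}
For each $p\ge41$ there is $c_p\in(0,1)$ with the following property. Let $s\ge\max\{1,h\}$ satisfy
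$V(s)\le\sigma^2/\eps^2$ and $s/h\le c_p\cK$. For every algorithm with
\[
T\le c_p\,\cK h\,(s/h)^{1-40/p},
\]
there is a Gaussian instance on $\R^p$, satisfying Assumptions~\ref{a:smooth} and~\ref{a:var}, on
which $\Prob(\norm{\nabla f(\hat x)}\ge2\eps)\ge1/2$.
\end{theorem}
\begin{proof}See Appendix~\ref{pf:main}.\end{proof}

\begin{corollary}\label{co:transient}
Let $p\ge41$, and let $\Gamma$ exceed a suitable absolute constant. There are $\alpha,c>0$,
depending only on $p$ and $\Gamma$, such that on every graph with $nD_\alpha L\Delta/\sigma^2\ge1/c$,
\[
c\,nD_\alpha^2\,\frac{L\Delta}{\sigma^2}\ \le\ T_{\rm tr}\ \le\
\Bigl\lceil nD^2\,\frac{L\Delta}{\sigma^2}\Bigr\rceil .
\]
\end{corollary}
\begin{proof}
The upper bound follows from \eqref{eq:upper}. For the lower bound, choose $\alpha\in(0,1)$ with
$c_p\alpha^{40/p-1}\ge2\Gamma^2$. Take $s=D_\alpha\ge1$, and choose $\eps$ so that $h=\alpha D_\alpha$.
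Then $V(s)\le nh=\sigma^2/\eps^2$. For small $c$ we also have
$\cK=\alpha nD_\alpha L\Delta/\sigma^2\ge1/(c_p\alpha)$, and hence $\cK h\ge1$.
Theorem~\ref{thm:graph} therefore applies to $T=\lceil\Gamma^2\cK h\rceil$. It gives
$\cR_p(T)>\eps^2\ge\Gamma\sigma\sqrt{L\Delta/(nT)}$. Thus
$T_{\rm tr}>\Gamma^2\alpha^2nD_\alpha^2L\Delta/\sigma^2$.
\end{proof}

\begin{remark}
For fixed $\alpha$ and large $n$, we have $D_\alpha=\Theta(D)$ on rings, square grids and static
exponential graphs. With $L,\Delta,\sigma$ and $p\ge41$ fixed, the optimal transient time is
therefore $\Theta(n^3)$ on directed and undirected rings, $\Theta(n^2)$ on the grid, and
$\Theta(n\log^2n)$ on the exponential graph. Data heterogeneity plays no part in these lower
bounds.
\end{remark}

\subsection{Faster Rates in Low Dimension}

\begin{theorem}\label{thm:low}
Let $p\le4$ and $\cK\ge2$. Under Assumptions~\ref{a:graph}--\ref{a:var}, there is an algorithm with
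$\E\norm{\nabla f(\hat x)}^2\le\eps^2$ after
\[
T\le\Bigl((h+\cK)\,\cK^{(p-3)_+/2}+D\Bigr)\,(2+\log\cK)^{O(1)}
\]
rounds.
\end{theorem}
\begin{proof}See Appendix~\ref{pf:low}.\end{proof}

For $p\le3$ the rate is $\widetilde O((\sigma^2/n+L\Delta)/T)$ after $\widetilde O(D)$ rounds. For
$p=4$ it is $\widetilde O(T^{-2/3})$. The algorithm floods the network only $O(\log\cK)$ times, but
its messages are long.

\section{Conclusions}\label{sec:concl}

The rate that defines linear speedup is minimax optimal in every dimension from $14$ on, and it is
not optimal in dimensions up to $4$. From dimension $41$ on, the transient time $nD^2$ is
unavoidable on the usual topologies. The smallest dimension in which SGD is optimal lies between
$5$ and $14$, and we do not know its value. The constants in our lower bounds are very small, and
we have not tried to improve them or the exponent $40/p$.

\appendix
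\section{Proofs}

\subsection{Proof of Lemma~\ref{l:geom}}\label{pf:geom}

\textbf{Step 1: the pieces fit.} We claim that
\[
\Phi_j(0,y)=U_j(y),\qquad\Phi_j(\ell_j,y)=(U_j+2\ell_j\beta_j)(y-z),
\]
and that $\partial_u\Phi_j$ equals $2\beta_0(y)$ and $2\beta_0(y-z)$ at these two ends. This is clear
for $j=0$. At $v=0$ and $v=A$, formula \eqref{eq:pass} gives, respectively,
\[
H_l\beta_j(y-c_l;\rho_l)+\bigl(U_{j-1}+2(\delta_l-A)\beta_{j-1}\bigr)(y-d_l)
\quad\text{and}\quad
H_{l+1}\beta_j(y-c_{l+1};\rho_{l+1})+U_{j-1}(y-c_{l+1}).
\]
Its $u$-derivative at both ends is $2\beta_0(\tilde y)$, because $\theta'$ and all $\eta_r'$ vanish
there. We have $\delta_0=A$ and $\delta_l=A+\ell_{j-1}$ for $l\ge1$. By induction, the claim holds and
the pieces join to a $C^1$ function.

\textbf{Step 2: part (a).} Note that $2^{-j-2}K_{j-1}\le A\le K_{j-1}/4$ and $A\ge\sqrt{K_j}$. In
\eqref{eq:pass}, the total coefficient of $\beta_q(\tilde y)$ lies in $[K_q/4,6K_q]$ for each $q<j$.
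The two level-$j$ coefficients are nonnegative and sum to at most $5K_j$. Thus
$0\le\Phi_j\le6\sum_{q\le j}K_q\le CK_j$. Using \eqref{eq:order} and induction, we also see that
\begin{equation}\label{eq:supp}
\Phi_j(u,\cdot)\ \text{vanishes outside}\ (1-\lambda)c_l+\lambda c_{l+1}+B(3R_{j-1}),
\end{equation}
where $\lambda=0$ in room $l$ and $\lambda=\eta_3$ in passage $l$. This set lies in $B(2R_j)$.

The function $(\norm y-\rho)_+^2$ is the squared distance from $y$ to $B(\rho)$, and its gradient
in $(y,\rho)$ is Lipschitz on $\rho\ge0$. Hence the gradient of $\beta_q(y;\rho)$ in $(y,\rho)$ is
bounded by $C/w_q$ and is $C/w_q^2$-Lipschitz.

After equal profiles are collected, each term of \eqref{eq:pass} has the form
$a(v)\beta_q(y-c(v);\rho(v))$, where $c$ and $\rho$ may be constant. Since $\eta_r'\le6/A$ and
$\norm{c_{l+1}-d_l}\le3R_j$, we have $\norm{c'},|\rho'|\le1$ and $\norm{c''},|\rho''|\le C/A$. At
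most four coefficients vary, and they satisfy $|a'|\le C\sqrt{K_q}$ and $|a''|\le C$. The gradient
and the (almost everywhere) Hessian of such a term are bounded by
\[
C\Bigl(|a'|+\frac{K_q}{w_q}\Bigr)\qquad\text{and}\qquad
C\Bigl(|a''|+\frac{|a'|}{w_q}+\frac{K_q}{w_q^2}+\frac{K_q}{w_qA}\Bigr).
\]
Here $K_q/w_q^2=4^{-q}$ and $K_q/(w_qA)\le2^{-q}$. Summing over $q$ gives the bounds $C\sqrt{K_j}$
and $C$ in passages. The same estimate covers $\Phi_0$.

In a room, the first term of \eqref{eq:room} is constant for $\norm{y-c_l}\le2R_{j-1}$, and the
second vanishes elsewhere. So the constants do not grow with $j$.

\textbf{Step 3: the slope of a stack.} Let $W=\sum_{q\le r}a_q\beta_q$ with all $a_q\ge K_q/4$. We
claim that
\begin{equation}\label{eq:stack}
\norm y\ge1\ \text{and}\ \norm{\nabla W(y)}\le\tfrac12\quad\Longrightarrow\quad\beta_r(y)\le4^r/K_r .
\end{equation}
All the gradients point toward the origin, so
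$\norm{\nabla W(y)}\ge4^{-q}\norm y\sqrt{\beta_q(y)}$ for every $q\le r$.

Suppose $\norm y\le w_r/2$, and take the least $q$ with $\norm y\le w_q/2$. Then $\norm y\ge4^q$ by
\eqref{eq:order}, and $\sqrt{\beta_q(y)}\ge3/4$. The slope is at least $3/4$, a contradiction. So
$\norm y>w_r/2$, and the choice $q=r$ gives \eqref{eq:stack}.

\textbf{Step 4: parts (b) and (c).} In room $l$, part (b) follows by induction if
$\norm{y-c_l}\le2R_{j-1}$. Otherwise $\partial_u\Phi_j=0$.

Now take a point of passage $l$ with $\norm{\nabla_y\Phi_j}\le1/8$. If it lies in the first quarter
and $\norm{\tilde y}\ge w_j$, only the first term of \eqref{eq:pass} contributes, and
$\partial_u\Phi_j\le0$.

In every other case the first term is locally constant in $y$ or, when $l=0$, is a multiple of
$\beta_j(\tilde y)$. For $l\ge1$ this uses $\norm{d_l-c_l}+w_j\le\rho_l$. So the $y$-gradients of all
collected terms point toward $c(v)$, and every partial sum of them has norm at most $1/8$. With
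all profiles evaluated at $\tilde y$,
\[
\partial_u\Phi_j=2\beta_0+2\theta'(\beta_{j-1}-\beta_0)+E,
\]
where $E$ depends on the quarter as follows.
\begin{enumerate}
\item If $l=0$, then $E=0$. Otherwise $E=-\eta_1'H_l(1-\beta_j)\in[-60\norm{\tilde y}^2/A,\,0]$.
\item $E=2\eta_2'\delta_l(\beta_j-\beta_{j-1})\in[0,\,C2^j\beta_j]$.
\item $E=-\langle c',\nabla_y\Phi_j\rangle\in[-1/8,\,1/8]$.
\item $E$ is $\eta_4'\rho_{l+1}$ times the norm of the $y$-gradient of the second term of
\eqref{eq:pass}, so $E\in[0,\,1/8]$.
\end{enumerate}
If $\norm{\tilde y}<1$, then $\beta_0\ge1-2/K_0$ and $E\ge-1/8$. Hence $\partial_u\Phi_j\ge3/2$.

If $\norm{\tilde y}\ge1$, then \eqref{eq:stack} gives $\beta_0\le\beta_{j-1}\le4^{j-1}/K_{j-1}$. In the
second quarter it also gives $\beta_j\le4^j/K_j$. Hence
$\partial_u\Phi_j\le1/8+C8^j/K_{j-1}\le1/2$.

For $j=0$ we have $|\partial_u\Phi_0-2\beta_0|\le\norm{\nabla_y\Phi_0}$, and the same two cases apply.
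This proves (b).

In the first quarter of passage $0$ the center is $0$, and in the last quarter of passage $m$ it is
$z$. In both, $E=0$ at every point. Part (c) follows. \qed

\subsection{Proof of Lemma~\ref{l:f0}}\label{pf:f0}

The derivative $\varphi''$ is bounded, and it is nonzero only where $|\partial_u\Phi_J|\le3$.
Smoothness therefore follows from Lemma~\ref{l:geom}(a). The first two terms of \eqref{eq:f0} sum
to at least $u+(5/2-2u)_+\ge0$. Thus $\inf f_0\ge-CK_J$, while $f_0(0)\le5/2$.

Suppose $\norm{\nabla f_0(u,y)}<1/8$. We have
$\partial_uf_0=1-2\psi'-\varphi'\partial_u\Phi_J$. If $u\le1$, then $\psi'=1$ and
$\partial_uf_0\le-1$, which is impossible.

Let $1\le u\le A_J/4$. The $y$-gradients of the $\psi$-term and of $-\Phi_J$ are both nonnegative
multiples of $y$, so each has norm below $1/8$. If $\norm y<1$, Lemma~\ref{l:geom}(c) gives
$\partial_uf_0\le-1/2$. If $\norm y\ge1$, then $\psi'\le\sqrt2/8$, and the same lemma gives
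$\partial_uf_0\ge1/2-\sqrt2/4>1/8$. Both are impossible.

Let $u\ge A_J/4$. If $\psi'>0$, then $\norm y>2R_J$. In that case $\nabla\Phi_J=0$ and
$\psi'\le\sqrt2/8$, so $\partial_uf_0>1/2$. Hence $\psi'=0$. Lemma~\ref{l:geom}(b) now excludes
$u\le\ell_J-1$. For $u>\ell_J-1$ and $\norm{y-z}>w_J$ we have $\partial_uf_0=1$. The only remaining
possibility is $\norm{y-z}\le w_J$. \qed

\subsection{Proof of Lemma~\ref{l:hide}}\label{pf:hide}

Split the expectation according to whether $\norm{y-z}\le R_j$, and use polar coordinates about
$y$. This gives
\[
\E\kappa_j(y-z)\le\Bigl(\frac{w_{j+1}}{R_j}\Bigr)^k\Bigl(2+k\log\frac{R_j}{w_{j+1}}\Bigr),
\qquad\frac{w_{j+1}}{R_j}\le C4^jK_{j+1}^{1/2-b^2}.
\]
Since $b^2-1/2=137/882>136/882=b(1-b)$, the expectation is at most $C\zeta_{j+1}$.

The fields $F$, $F_l$ and $F_l^+$ have norm at most $C\sqrt{K_j}$. So it suffices to bound the
conditional probability that they differ at $x$.

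Let $u\ge u_{l+1}$. By \eqref{eq:supp}, $F(x)\ne0$ requires $y$ to lie within $3R_{j-1}$ of a fixed
convex combination of at most two centers whose indices exceed $l$. One of its coefficients is at
least $1/2$. The conditional probability is therefore at most
$(6R_{j-1}/R_j)^k\le C\zeta_j$. This proves the bound for $F_l^+$. The same estimate covers $F_l$
for $u\ge u_{l+1}$ and in the last quarter of passage $l$.

In the first three quarters of passage $l$, the event $F(x)\ne F_l(x)$ requires
\[
\norm{y-d_l-\eta_3(c_{l+1}-d_l)}\le w_j .
\]
If $\norm{y-d_l}\le2w_j$, then $\kappa_{j-1}(y-d_l)\ge2^{-k}$ and there is nothing to prove.
Otherwise the event is possible only if $\eta_3\ge\norm{y-d_l}/(6R_j)$. It then confines $c_{l+1}$ to
a $\cG_l$-measurable ball of radius $w_j/\eta_3$. Its conditional probability is at most
$(w_j/(\eta_3R_j))^k\le6^k\kappa_{j-1}(y-d_l)$. \qed

\subsection{Proof of Lemma~\ref{l:game}}\label{pf:game}

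\textbf{Step 1: level zero.} Fix one guess $a$. By \eqref{eq:cond}, it depends on at most $S/K_0^2$
answers. By transitivity, the queries that produced these answers depend on no other answers. Let
$\E_0$ denote expectation when the field is replaced by zero. Under $\E_0$ the guess is independent
of $z$, so $\E_0\kappa_0(a-z)\le C\zeta_1$.

Given $z$ and the seed, let $Z$ be the likelihood ratio of the visible answers with respect to pure
noise. Each has a conditional mean of norm at most $C\sqrt{K_0}$. Integrating out the answers one
at a time gives
\[
\E_0Z^r\le\exp\Bigl(Cr^2\cdot\frac{S}{K_0^2}\cdot\frac{K_0}{S}\Bigr)\qquad(r\ge1).
\]
Take $r=\log K_1$. Since $0\le\kappa_0\le1$, H\"older's inequality yields
\[
\E\kappa_0(a-z)\le(\E_0Z^r)^{1/r}\,(C\zeta_1)^{1-1/r}\le C\zeta_1 .
\]
By Markov's inequality, the probability of winning is at most $CM_0\zeta_1=CK_1^{-\nu}$.

\textbf{Step 2: an auxiliary experiment.} Fix $j\ge1$ and a strategy. Write its queries as
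$x_i^{(t)}=(u_i^{(t)},y_i^{(t)})$, and put $m=m_j$ and $\omega=M_{j-1}/(nN_{j-1})$. We run the same
strategy with a landscape of the same law, but we change the means of the answers.

Let $t_0=0$. For $1\le l\le m$, let $t_l$ be the first round $t>t_{l-1}$ in which
\[
t=t_{l-1}+N_{j-1}\qquad\text{or}\qquad
\omega\sum_{t_{l-1}<t'\le t}\ \sum_i\kappa_{j-1}\bigl(y_i^{(t')}-d_l\bigr)\ge1 .
\]
The queries of round $t$ decide whether $t=t_l$, so this is known before they are answered. We
answer with $F_l$ in rounds $t_{l-1}<t<t_l$, with $F_l^+$ in round $t_l$, and with $F$ after round
$t_m$. Note that $t_m\le mN_{j-1}=N_j$.

All fields used before round $t_l$ are $\cG_l$-measurable. This has the following consequence.
\begin{quote}
$(*)$\quad The times $t_1,\dots,t_l$, and all queries and guesses through round $t_l$, are functions
of $\cG_l$, the seed and the noise.
\end{quote}

\textbf{Step 3: the two experiments are close.} Consider the joint law of the landscape, the seed
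and the answers. By the chain rule, the relative entropy of the auxiliary law with respect to the
true law is $(k+1)/(2S)$ times the expected sum of the squared differences of the means. The
expectation is taken in the auxiliary experiment.

By $(*)$, Lemma~\ref{l:hide} applies to every query in rounds $t_{l-1}<t\le t_l$. The sum of the
terms $\kappa_{j-1}(y_i^{(t)}-d_l)$ over $t_{l-1}<t<t_l$ is less than $1/\omega$, and round $t_l$
contributes no such term. By \eqref{eq:cond}, $nN_j\le SK_j^{1+\gamma}$. Hence the relative entropy
is at most
\[
\frac{CK_j}{S}\Bigl(\frac m\omega+nN_j\zeta_j\Bigr)
=\frac{CK_j\,nN_j}{S}\Bigl(\frac1{M_{j-1}}+\zeta_j\Bigr)\le CK_j^{-\nu}.
\]
Payoffs lie in $[0,1]$. By Pinsker's inequality, the two expected payoffs differ by at most
$CK_j^{-\nu/2}$. From now on we work in the auxiliary experiment.

\textbf{Step 4: the exit is hidden until round $t_m$.} By $(*)$, the time $t_m$ and the guesses
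through that round are independent of $z=c_{m+1}$. By Lemma~\ref{l:hide} and Markov's inequality,
the strategy wins by round $t_m$ with probability at most $CM_j\zeta_{j+1}=CK_{j+1}^{-\nu}$.

\textbf{Step 5: each room is a smaller game.} Fix $l$. Condition on $\cG_{l-1}$, on $c_l$, on the
seed, and on the history through round $t_{l-1}$. This history does not involve $\Phi^{(l)}$. So
$\Phi^{(l)}$ keeps its original law, and the later noise is fresh.

Let $F^{(l)}$ be the field of $\Phi^{(l)}$. By \eqref{eq:room}, $F_l(u,y)$ is the sum of
$F^{(l)}(u-u_l,y-c_l)$ and a field that the conditioning has fixed. An agent in the level-$(j-1)$
game can therefore simulate a noisy query to $F_l$ with one query of its own.

Let the agents continue the given strategy in this way for $N_{j-1}$ rounds, each guessing
$y_i^{(t)}-c_l$ with weight $\omega$. Their queries and guesses use only visible answers, and the
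weights sum to $M_{j-1}$. So this is a valid strategy. Its queries agree with those of the auxiliary
experiment through round $t_l$. Since $d_l=c_l+z^{(l)}$, its payoff is exactly
$1-(t_l-t_{l-1})/N_{j-1}$, and the expectation of this is at most $\Psi_{j-1}$. Averaging over $l$
gives $\E[1-t_m/N_j]\le\Psi_{j-1}$.

Unless the level-$j$ strategy wins by round $t_m$, its payoff is at most $1-t_m/N_j$. Steps 3--5
thus give $\Psi_j\le\Psi_{j-1}+CK_j^{-\nu/2}$. Finally, $K_j\ge K_0^{(6/5)^j}$, so these errors and
$\Psi_0$ sum to at most $1/4$ when $K_0$ is large. \qed

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:graph}}\label{pf:main}

\textbf{Scaling.} Let $C_0$ be the constant in Lemma~\ref{l:f0}, and give every agent the function
\[
f(x)=\frac{256\,C_0\eps^2}{L}\,f_0\Bigl(\frac{Lx}{16\,C_0\eps}\Bigr).
\]
It is $L$-smooth, and its gradient is $16\eps$ times that of $f_0$ at the rescaled point. So noise
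of variance $\sigma^2$ corresponds to $S=\sigma^2/(256\eps^2)$, and the threshold $1/8$ corresponds to
$2\eps$. Let $K_J$ be the largest power of two not exceeding $\cK/(256C_0^2)$. Then
$f(0)-\inf f\le\Delta$.

Given a large number $K_*$ with $K_*^{1/b}\le K_J$, choose the other scales from the top down. As
long as the current scale $K$ satisfies $K^b\ge K_*$, let the next one be the least power of two
that is at least $K^b$. Then \eqref{eq:scales} holds, $J\ge1$, and $K_*\le K_0<K_*^{1/b}$.

If Lemma~\ref{l:core} applies, the algorithm fails with probability at least $1/2$ on average over
the landscape. It then does so for some fixed landscape.

\textbf{Theorem~\ref{thm:main}.} Take $k=13$. For $p>14$, let the function and the noise involve only
the first $14$ coordinates. One agent can simulate the whole network with $nT$ queries, so we may
apply Lemma~\ref{l:core} with one agent, for which $V(\tau)=\tau$.

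Let $K_*$ be a large absolute constant and $\tau=\max\{1,\lfloor S/K_0^2\rfloor\}$. Since $S\ge1/256$,
condition \eqref{eq:cond} holds. The assumption $\eps^2\le cL\Delta$ ensures $K_*^{1/b}\le K_J$. The
lemma covers all algorithms with at most $N_J/4$ queries, and
\[
\frac{N_J}4\ge\frac{SK_J}{8K_0^3}\gtrsim\frac{L\Delta\sigma^2}{\eps^4}.
\]
For the bound on $\cR_p(T)$, take $\eps^2$ to be a small constant times the stated minimum.

\textbf{Theorem~\ref{thm:graph}.} Take $k=p-1$, $K_*=\max\{C,(256s/h)^{1/\gamma}\}$ and
$\tau=\lceil s/(512K_0^2)\rceil$. For $p\ge41$,
\[
\frac3{b\gamma}=\frac{27783}{17(68p-951)}\le\frac{40}p .
\]
Hence $K_0^3\le C(s/h)^{40/p}$, and $s/h\le c_p\cK$ ensures $K_*^{1/b}\le K_J$.

We have $n\tau\le ns=256S\,s/h\le SK_0^\gamma$. If $\tau>1$, then $\tau\le s/(256K_0^2)$, and
\eqref{eq:V} gives $V(\tau)\le S/K_0^2$. So \eqref{eq:cond} holds. Lemma~\ref{l:core} completes the
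proof, since
\[
\frac{N_J}4\ge\frac{sK_J}{2048K_0^3}\ge c_p\,\cK h\,(s/h)^{1-40/p}.\qquad\qed
\]

\subsection{Proof of Corollary~\ref{co:mss}}\label{pf:mss}

It suffices to take $p=14$. As in \cite{ACD}, we lower the smoothness to $L'=c'L\eps/\sigma$, where
$c'$ is a small absolute constant. Let $f$ be any $L'$-smooth function with $f(0)-\inf f\le\Delta/2$.
Put $\delta=\eps/(4L')$ and $\chi(x)=\prod_{r=1}^{14}(1-|x_r|/\delta)_+$.

A sample $\xi$ consists of a uniformly shifted copy $\mathcal Z$ of $\delta\mathbb Z^{14}$ and
independent vectors $\xi_v\sim\mathcal N(0,\frac{\sigma^2}{56}I)$ for $v\in\mathcal Z$. Define
\[
g(x,\xi)=\sum_{v\in\mathcal Z}\chi(x-v)\bigl(\nabla f(v)+\xi_v\bigr),\qquad
\bar f=\delta^{-14}\chi*f .
\]
Then $\E g(x,\xi)=\nabla\bar f(x)$. The function $\bar f$ is $L'$-smooth, and
$\bar f(0)-\inf\bar f\le\Delta/2+7L'\delta^2\le\Delta$.

The weights $\chi(x-v)$ sum to one, and at most $2^{14}$ of them are nonzero. The corresponding
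points satisfy $\norm{\nabla f(v)-\nabla f(x)}\le\eps$. It follows that
$\|\nabla\bar f-\nabla f\|\le\eps$, and that the variance of $g$ is at most
$\eps^2+\sigma^2/4\le\sigma^2$.

The gradients of the weights are $O(1/\delta)$ and sum to zero. So the Jacobian of $g$ has second
moment $O((\eps^2+\sigma^2)/\delta^2)$, which is at most $L^2$ for small $c'$. Integration along a
segment gives \eqref{eq:mss}.

Each evaluation of $g$ can be simulated by at most $2^{14}$ Gaussian queries to $f$. The answers
are stored in case the sample is reused. Apply Theorem~\ref{thm:main} to the simulating algorithm,
with one agent and parameters $(L',\Delta/2,\sigma/2,2\eps)$. Its query budget is of order
$L'\Delta\sigma^2/\eps^4=c'L\Delta\sigma/\eps^3$. For the resulting $f$, we have
$\|\nabla\bar f(\hat x)\|\ge3\eps$ with probability at least $1/2$. \qed

\subsection{Proof of Theorem~\ref{thm:low}}\label{pf:low}

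Rescale so that $L=\eps=1$ and $\Delta=\cK$. When all agents query the same point, their average
answer has variance at most $h$.

\textbf{Step 1: the algorithm.} The agents keep a common box $Q$, a point $x\in Q$ and a slope $a$,
with the invariant
\begin{equation}\label{eq:trap}
f(y)+a\norm{y-x}>f(x)\qquad\text{for all }y\in\partial Q .
\end{equation}
It holds initially for $Q=[-5\cK,5\cK]^p$, $x=0$ and $a=1/4$. Each iteration shortens a longest side
by one third. The algorithm outputs $x$ once all sides are at most $1/8$, which takes a fixed
number $I=O(\log\cK)$ of iterations. Put $\delta=1/(100I)$.

Let $r>1/8$ be the length of a longest side. Take the two cross-sections of $Q$ at one third and two
thirds of this side. On each, place a grid with $2^q$ cells per side, where $q$ is least with
$4^q\ge50r/\delta$. Step 3 supplies estimates $\hat f(y)$ of $f(y)-f(x)$, with error at most
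$\delta r$, at all grid points.

Call a grid point \emph{good} if $\hat f(y)\le-a\norm{y-x}-\delta r$. Let $x'$ be a good point with
the least estimate, or $x'=x$ if there is none. Let $\Pi$ be the cross-section farther from $x'$, so
that its distance from $x'$ is at least $r/6$. Remove the outer third of $Q$ cut off by $\Pi$, and
replace $(x,a)$ by $(x',a+24\delta)$. The slope never exceeds $1/2$.

\textbf{Step 2: correctness.} Assume the estimates are accurate. Then
$f(x')\le f(x)-a\norm{x'-x}$. By the triangle inequality, \eqref{eq:trap} persists on the old
boundary.

Suppose it fails at some $y\in\Pi$. Then $\phi=f+a\norm{\cdot-x'}$ satisfies
$\phi(y)\le f(x')-4\delta r$. On $\Pi$, the gradient of $\phi$ is Lipschitz with constant
$1+6a/r\le25$. Write $y$ as a convex combination of the corners of its cell, whose diameter is at
most $2^{1-q}r$. Some corner $y'$ then has
\[
\phi(y')\le\phi(y)+50r^24^{-q}\le f(x')-3\delta r .
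\]
So $y'$ is good. Hence $x'$ was chosen among the good points, and yet
$\hat f(y')\le\hat f(x')-\delta r$. This contradiction proves the invariant.

At the end, \eqref{eq:trap} shows that $f+a\norm{\cdot-x}$ attains its minimum over $Q$ at an
interior point. At that point $\norm{\nabla f}\le a\le1/2$. Since $Q$ has diameter at most $1/4$, we
get $\norm{\nabla f(x)}\le3/4$.

\textbf{Step 3: the estimates.} View each grid as the last of $q+1$ nested dyadic grids. Join the
points of level $0$ to $x$, and join each new point of level $j$ to a nearest point of level $j-1$.
Level $j$ has $O(2^{j(p-1)})$ edges, each of length $\lambda=O(r2^{-j})$. It suffices to estimate the
increment of $f$ on each edge to within $\delta r/(q+1)$.

To do so, all agents query the same $N$ equally spaced points of the edge. The Riemann sum of their
average answers has bias at most $\lambda^2/N$ and variance at most $\lambda^2h/N$. By Chebyshev's
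inequality, the choice
\[
N=\bigl\lceil C\,4^{-j}(q+1)^2(h+r)/\delta^2\bigr\rceil
\]
gives the required accuracy with probability at least $3/4$.

Take the median of $O(\log\cK)$ repetitions on each edge. The probability of any failure in the
whole run is then at most $10^{-4}\cK^{-2}$. Even after a failure the output lies in the initial
box, where $\norm{\nabla f}\le12\cK$. Hence $\E\norm{\nabla f(\hat x)}^2\le1$.

We have $r\le10\cK$ and $4^q=O(\cK\log\cK)$. Up to powers of $\log\cK$, one iteration therefore
samples for
\[
\sum_{j=0}^q2^{j(p-1)}\bigl(1+4^{-j}(h+\cK)\bigr)=\widetilde O\bigl((h+\cK)\cK^{(p-3)_+/2}\bigr)
\]
rounds. All query points of an iteration are known when it begins. So one flood of $D$ rounds at
its end lets every agent compute the same estimates. \qed

\end{document}
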